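# The Meissner effect and the London and Ginzburg–Landau theories from BCS theory with a self-generated magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We minimize the BCS free energy jointly over the electron state and the magnetic field, in two and three dimensions. For weak electromagnetic coupling we prove three results. At every temperature below $T_c$, a small uniform applied field is expelled exactly, with a threshold independent of the volume. At every fixed temperature in $(0,T_c)$, the macroscopic field obeys the London equation with the BCS superfluid density. Near $T_c$, the free energy converges to that of the full Ginzburg–Landau functional, in which the field is a variable, also in the thermodynamic limit. As a consequence, BCS theory has a vortex phase.

## 1. Introduction

### 1.1 Previous results

A superconductor expels a weak magnetic field. In BCS theory this is a statement about the Bogoliubov–de Gennes equations coupled to Ampère's law. The best previous results known to me are the following.

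- Chenn and Sigal [CS] studied the coupled system. They constructed normal states and minimizers with prescribed flux, and gave conditions for nonzero pairing. They did not determine which state an applied field selects.
- Frank, Hainzl, Seiringer and Solovej [FHSS] derived the Ginzburg–Landau (GL) functional near $T_c$ for a *prescribed* field. Nonzero flux was treated in [FHL] for the linearized problem, and by Deuchert, Hainzl and Maier [DHM] for the full problem. These works have no field energy, hence no screening, and the nonlinear results fix the macroscopic period. Frank, Hainzl and Ou Yang [FHO] treat critical points without fields.
- The translation-invariant theory is developed in [HHSS, HS]. Conditions for its minimizer to be a global minimizer at zero field are given in [DGHL].
- Bru and de Siqueira Pedra [BP] obtained a Meissner effect for a different, BCS-like lattice model.

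To my knowledge, flux expulsion, the London equation, and GL theory with a self-generated field have not previously been derived from the BCS functional.

### 1.2 The model

Let $d\in\{2,3\}$ and $\mu>0$. Let $V\ge0$ be a nonzero radial Schwartz function, and put $v=\sqrt V$. For $A\in H^1_{\rm loc}(\mathbb R^d;\mathbb R^d)$ put $h_A=(-i\nabla-A)^2-\mu$ and $B=\operatorname{curl}A$. For $d=2$, magnetic fields point in the third direction.

A *state* is a pair $(\Gamma,A)$ with
$$0\le\Gamma=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix}\le1\quad\text{on }L^2(\mathbb R^d)\oplus L^2(\mathbb R^d)$$
that is periodic for some lattice. This means that each lattice translate is a gauge transform $(e^{i\vartheta}\gamma e^{-i\vartheta},e^{i\vartheta}\alpha e^{i\vartheta},A+\nabla\vartheta)$ with $\vartheta\in H^2_{\rm loc}$. The flux is not prescribed.

Write $\tau$ for the trace per unit volume and $\mathbb M$ for the mean of a periodic function. We require $\tau((h_A+\mu+1)\gamma)<\infty$. For a kernel $\phi$ put $\|\phi\|_\tau^2=\mathbb M_y\int|\phi(x,y)|^2dx$ and $(v\phi)(x,y)=v(x-y)\phi(x,y)$. In an applied field $H$ the free energy is
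$$\mathcal G_{T,H}=\mathcal F_T+\sigma\,\mathbb M|B-H|^2,\qquad \mathcal F_T(\Gamma,A)=\tau(h_A\gamma)+T\tau(\Gamma\ln\Gamma)-\|v\alpha\|_\tau^2 .$$
Here $\mathcal F_T$ is the standard BCS functional of [FHSS, DHM], without direct and exchange terms. The constant $\sigma$ is inversely proportional to the squared charge. Let $F_T$ be the infimum of $\mathcal F_T(\cdot,0)$ over translation-invariant states.

We write $\hat u(p)=\int e^{-ipx}u\,dx$, $\int_p=(2\pi)^{-d}\int dp$, $\xi=p^2-\mu$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Radial functions of $p$ are also regarded as functions of $\xi\ge-\mu$. Put
$$\kappa_T(y)=\frac{\tanh(\sqrt y/2T)}{\sqrt y}=4T\sum_{n\ge0}\frac1{\omega_n^2+y},\qquad\omega_n=(2n+1)\pi T .$$
The top eigenvalue of the compact operator $v\kappa_T(h_0^2)v$ on $L^2(\mathbb R^d)$ decreases from $\infty$ to $0$ as $T$ increases. It equals $1$ at the critical temperature $T_c$. We use one of two hypotheses:

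**(P)** $\hat V\ge0$, as for a Gaussian.

**(S)** The top eigenvalue at $T_c$ is simple.

By Perron–Frobenius, (P) implies (S).

### 1.3 Results

**Theorem A (Meissner effect).** *Assume (P). There are $\sigma_0,c_0,C_0>0$, depending only on $V,\mu,d$, with the following property. Let $\sigma\ge\sigma_0$ and $0\le T<T_c$. For every lattice, every periodic Lipschitz $H$ with $\sigma\|H\|_\infty\le c_0(T_c-T)$, and every state periodic for that lattice,*
$$\mathcal G_{T,H}(\Gamma,A)\ \ge\ F_T+\sigma\mathbb M|H|^2+\frac\sigma2\mathbb M|B|^2-\frac{C_0\sigma^2}{T_c-T}\,\mathbb M|\operatorname{curl}H|^2 .$$
*In particular, for such a constant $H$ the infimum is $F_T+\sigma|H|^2$, and every minimizer has $B\equiv0$. If also $T>0$, the minimizer is unique up to gauge and is the homogeneous BCS state.*

For the homogeneous state, $2V\alpha$ is a real Fourier multiplier $g$ after a choice of phase. With $E=\sqrt{\xi^2+g^2}$, define the superfluid density
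$$n_s(T)=\int_p\Big[\frac12\Big(1-\frac\xi E\tanh\frac E{2T}\Big)-\frac{p_1^2}{2T}\operatorname{sech}^2\frac E{2T}\Big].$$

In the next two theorems, fix a lattice $\mathcal L$ and an $\mathcal L$-periodic $\mathsf H\in L^2_{\rm loc}$. Put $H(x)=\varepsilon^2\mathsf H(\varepsilon x)$, and let $G_\varepsilon(\mathcal L)$ be the infimum of $\mathcal G_{T,H}$ over $\varepsilon^{-1}\mathcal L$-periodic states. The rescaled fields are $\mathsf A_\varepsilon(Z)=\varepsilon^{-1}A(Z/\varepsilon)$ and $\mathsf B_\varepsilon=\operatorname{curl}\mathsf A_\varepsilon$.

**Theorem B (London theory).** *Assume (P). Fix $0<T<T_c$ and let $\sigma=\varepsilon^{-2}$. Then $n_s>0$ and*
$$\lim_{\varepsilon\to0}\frac{G_\varepsilon(\mathcal L)-F_T}{\varepsilon^2}=\min_{\mathsf A\ \mathcal L\text{-periodic}}\mathbb M\big[n_s|\mathsf A|^2+|\operatorname{curl}\mathsf A-\mathsf H|^2\big].$$
*For states within $o(\varepsilon^2)$ of the infimum, $\mathsf B_\varepsilon$ converges in $L^2_{\rm loc}$ to the periodic solution of the London equation $\operatorname{curl}\operatorname{curl}(\mathsf B-\mathsf H)+n_s\mathsf B=0$.*

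The penetration depth is therefore $\sqrt{\sigma/n_s(T)}$.

Under (S), let $\varphi$ be the real normalized top eigenfunction of $S=v\kappa_{T_c}(h_0^2)v$. It is radial. With $t=\widehat{v\varphi}$, define the positive constants
$$\Lambda_0=\tfrac14\langle x_1\varphi,(1-S)x_1\varphi\rangle+2\int_p|\kappa_{T_c}'(\xi^2)|\,t^2p_1^2,\qquad \Lambda_1=\frac1{2T_c}\int_pt^2\operatorname{sech}^2\frac\xi{2T_c},$$
$$\Lambda_2=2\int_p|\kappa_{T_c}'(\xi^2)|\,t^4,\qquad\chi=\frac1{24T_c}\int_p\operatorname{sech}^2\frac\xi{2T_c}.$$
The $\Lambda_i$ agree, up to normalization, with the coefficients in [FHSS]. The constant $\chi$ accounts for Landau diamagnetism. The GL energy density is
$$\mathfrak e_{\rm GL}=\Lambda_0|(\nabla-2i\mathsf A)\Psi|^2-D\Lambda_1|\Psi|^2+\Lambda_2|\Psi|^4+\chi|\mathsf B|^2+\sigma|\mathsf B-\mathsf H|^2,\qquad \mathsf B=\operatorname{curl}\mathsf A.$$
Let $E_{\rm GL}(\mathcal L)$ be the infimum of $\mathbb M\,\mathfrak e_{\rm GL}$ over pairs $(\Psi,\mathsf A)\in H^1_{\rm loc}$ that are $\mathcal L$-periodic up to gauge transformations $(e^{2i\vartheta}\Psi,\mathsf A+\nabla\vartheta)$. Put $F^{\rm n}_T=-T\int_p\ln(1+e^{-\xi/T})$.

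**Theorem C (Ginzburg–Landau theory).** *Assume (S). There is $\sigma_0(V,\mu,d)$ such that the following holds for fixed $\sigma\ge\sigma_0$ and $D\in\mathbb R$, with $T=T_c(1-D\varepsilon^2)$ and $\varepsilon\to0$.*

*(a) We have $\varepsilon^{-4}(G_\varepsilon(\mathcal L)-F_T^{\rm n})\to E_{\rm GL}(\mathcal L)$. For states within $o(\varepsilon^4)$ of the infimum, along a subsequence and after gauge transformations, there is a GL minimizer $(\Psi,\mathsf A)$ such that $\mathsf A_\varepsilon\rightharpoonup\mathsf A$ in $H^1_{\rm loc}$, $\mathsf B_\varepsilon\to\mathsf B$ in $L^2_{\rm loc}$, and*
$$\varepsilon^{-1}(v\alpha)(Z/\varepsilon+r,Z/\varepsilon)\to\Psi(Z)\varphi(r)\quad\text{in }L^2_{\rm loc}(dZ;L^2(dr)).$$
*The same holds if the flux per cell is prescribed in both problems.*

*(b) For constant $\mathsf H$, the limit holds with no restriction on the period:*
$$\varepsilon^{-4}\big(\inf_{\mathcal L}G_\varepsilon(\mathcal L)-F_T^{\rm n}\big)\to\inf_{\mathcal L}E_{\rm GL}(\mathcal L).$$

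**Corollary D (vortex phase).** *In Theorem C(b), suppose that $D>0$ and*
$$\frac{D\Lambda_1}{2\sqrt{\Lambda_2(\sigma+\chi)}}<\frac{\sigma|\mathsf H|}{\sigma+\chi}<\frac{D\Lambda_1}{2\Lambda_0}.$$
*There is $c>0$ such that, for small $\varepsilon$, every state within $c\varepsilon^4$ of the infimum over all periodic states has both $\alpha\ne0$ and $\mathbb MB\ne0$.*

This interval is nonempty for large $\sigma$. So the order $T_c-T$ of the threshold in Theorem A is sharp.

**Scope.** The constant $\sigma_0$ is not explicit, and I do not claim that the results reach type I superconductors. Samples with boundary are not treated, and no convergence rates are given.

**Method.** We expand the free energy in the *square* of the Bogoliubov–de Gennes Hamiltonian. This gives an exact identity with a nonnegative remainder (Proposition 2). Localizing it gives a GL-type lower bound for all states, all $L^2$ magnetic fields and all volumes (Proposition 7). The sharp limits then follow from weak lower semicontinuity.

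Several ingredients are borrowed. Squaring is familiar from formal gradient expansions. The variable $v\alpha$ and the magnetic phase factors follow [FHL, DHM]. The combination of a one-body spectral gap with the symmetry of $\alpha$ comes from [FHSS], and the Perron–Frobenius argument from [HS]. Section 6 uses Bogomolny's identity.

In Sections 3–6, constants do not depend on the state, the lattice, $\sigma$ or $T$.

## 2. An exact identity

Periodic operators form a von Neumann algebra with semifinite trace $\tau$, so the Hölder and Klein inequalities hold. Put $L=h_A+\mu+1$. The diamagnetic inequality gives
$$\|L^{-1}\|_\tau\le C,\qquad\|e^{-\beta L}\|_{L^1\to L^2}\le Ce^{-\beta}\beta^{-d/4}.$$

A *pair field* is a symmetric kernel $\phi$, periodic in the same sense as $\alpha$, such that $\|\phi\|_\tau<\infty$ and $\Delta=-2v\phi$ is a bounded operator. For every state, $v\alpha$ is a pair field. Indeed $\alpha\alpha^*\le\gamma$, and $V\alpha=\int_p\hat V(p)e^{ipx}\alpha e^{-ipx}$ has norm at most $\int_p|\hat V|$.

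For $T>0$ put
$$K_\Delta=\begin{pmatrix}h_A&\Delta\\ \Delta^*&-h_{-A}\end{pmatrix}=K_0+K',\qquad\Gamma_\Delta=(1+e^{K_\Delta/T})^{-1}.$$
The following series converges in $L^2(\tau)$:
$$\Gamma_\Delta-\Gamma_0=-2T\sum_{n\ge0}\operatorname{Re}\big[(K_\Delta-i\omega_n)^{-1}-(K_0-i\omega_n)^{-1}\big].\tag{1}$$
The upper left entry of the bracket is
$$(h_A-i\omega_n)^{-1}\Delta\,[(K_\Delta-i\omega_n)^{-1}]_{22}\,\Delta^*(h_A-i\omega_n)^{-1}.$$
After multiplication by $L^{1/2}$ on both sides, its $L^1(\tau)$ norm is $O(\omega_n^{-2})$. Hence $(\Gamma_\Delta,A)$ is a state.

By the Gibbs variational principle, $\Gamma_\Delta$ is the unique minimizer, at fixed $A$, of
$$\tau(h_A\gamma)+\operatorname{Re}\tau(\Delta^*\alpha)+T\tau(\Gamma\ln\Gamma).$$
To justify this here, apply Klein's inequality with the weight $(1+K_\Delta^2/M^2)^{-1}$. Then let $M\to\infty$, using $M^2[(K_\Delta-iM)^{-1}-(K_0-iM)^{-1}]\to K'$ in $L^2(\tau)$.

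Call the minimum $\Omega(\Delta)$, and set $\mathcal J(\phi,A)=\|\phi\|_\tau^2+\Omega(\Delta)$. Completing the square gives
$$\mathcal F_T(\Gamma,A)\ge\mathcal J(v\alpha,A),\qquad\mathcal J(\phi,A)=\mathcal F_T(\Gamma_\Delta,A)+\|\phi-v\alpha_\Delta\|_\tau^2.\tag{2}$$

**Lemma 1.** *There is $C_*(V,\mu,d)$ such that every state has a pair field $\phi$ with $\operatorname{ess\,sup}_y\|\phi(\cdot,y)\|_2\le C_*$ and*
$$\mathcal F_T(\Gamma,A)\ge\mathcal J(\phi,A)+\|v\alpha-\phi\|_\tau^2 .$$
*Equality requires $\Gamma=\Gamma_{-2V\alpha}$. If $\alpha=0$, then $\phi=0$.*

We call pair fields with this bound *regular*.

*Proof.* Take $\Delta=-2V\alpha$ and $\phi=v\alpha_\Delta$. The inequality and the equality statement follow from (2).

The upper right entry of $[K_\Delta,\Gamma_\Delta]=0$ shows that $Y=L\alpha_\Delta+\alpha_\Delta\bar L$ satisfies $\|Y\|\le2\|\Delta\|+2(\mu+1)$. Therefore
$$\alpha_\Delta=\int_0^\infty e^{-\beta L}Ye^{-\beta\bar L}d\beta$$
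is uniformly bounded from $L^1$ to $L^2$, since $d<4$. ∎

Let $g(\xi)$ be any real Schwartz function. Define the following functions of $\xi$:
$$E=\sqrt{\xi^2+g^2},\quad k=\kappa_T(E^2),\quad R_n=(\omega_n^2+E^2)^{-1/2},\quad f=\frac\xi2-T\ln\Big(2\cosh\frac E{2T}\Big)+\frac{g^2k}4 .$$
Write $\mathbf R_n=R_n(h_A)\oplus R_n(h_{-A})$, and define $\mathbf g$ likewise. In the sense of forms, put
$$W=K_\Delta^2-K_0^2-\mathbf g^2=\begin{pmatrix}\Delta\Delta^*-g(h_A)^2&h_A\Delta-\Delta h_{-A}\\ \Delta^*h_A-h_{-A}\Delta^*&\Delta^*\Delta-g(h_{-A})^2\end{pmatrix},\qquad X_n=\mathbf R_nW\mathbf R_n .$$
Finally, let $\ell(x)=x-\ln(1+x)\ge0$.

**Proposition 2.** *For every pair field,*
$$\mathcal J(\phi,A)=\tau f(h_A)+\Big[\|\phi\|_\tau^2-\tau\big((v\phi)^*k(h_A)\,v\phi\big)\Big]+\frac T2\sum_{n\ge0}\tau\,\ell(X_n).\tag{3}$$

*Proof.* The function $\beta\mapsto\Omega(\beta\Delta)$ is concave. By (1) it has the supergradient
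$$\operatorname{Re}\tau(\Delta^*\alpha_{\beta\Delta})=\tfrac12\tau\big(K'(\Gamma_{\beta\Delta}-\Gamma_0)\big)=-T\sum_n\operatorname{Re}\tau\big(K'(K_{\beta\Delta}-i\omega_n)^{-1}\big).$$
We used that $K'(K_0-i\omega_n)^{-1}$ is off-diagonal. The terms are $O(\omega_n^{-2})$, uniformly for $\beta\in[0,1]$.

The operator $M_\beta=(K_{\beta\Delta}-i\omega_n)\mathbf R_n$ is bounded and boundedly invertible. Since $K',\mathbf R_n\in L^2(\tau)$, both $\dot M_\beta=K'\mathbf R_n$ and $M_\beta^*M_\beta-1$ lie in $L^1(\tau)$. Thus
$$\frac d{d\beta}\tau\ln(M_\beta^*M_\beta)=2\operatorname{Re}\tau(\dot M_\beta M_\beta^{-1})=2\operatorname{Re}\tau\big(K'(K_{\beta\Delta}-i\omega_n)^{-1}\big).$$
We have $M_1^*M_1=1+X_n$ and $M_0^*M_0=1-\mathbf g^2\mathbf R_n^2$. Integration gives
$$\Omega(\Delta)=\Omega(0)+\frac T2\sum_n\tau\big[\ell(X_n)-X_n+\ln(1-\mathbf g^2\mathbf R_n^2)\big].$$
Now insert $\Omega(0)=-T\tau\ln(1+e^{-h_A/T})$ and the identities
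$$\frac T2\sum_n\tau X_n=\frac14\tau\big(k(h_A)(\Delta\Delta^*-g(h_A)^2)\big),\qquad\prod_n(1-g^2R_n^2)=\frac{\cosh(\xi/2T)}{\cosh(E/2T)}.\qquad∎$$

## 3. Reference states

We use (3) with $g=2st$, where $s\ge0$, $t=\widehat{v\varphi}$, and $\varphi$ is real, radial and normalized. Put $S=vk(h_0)v$. There are two families of references.

**(i)** Under (S), take $T$ near $T_c$ and $s=0$. Let $\varphi$ be the top eigenfunction of $S$, chosen continuously in $T$, with eigenvalue $\lambda$. First-order perturbation theory gives
$$\lambda=1+D\Lambda_1\varepsilon^2+o(\varepsilon^2)\quad\text{at }T=T_c(1-D\varepsilon^2).\tag{4}$$

**(ii)** Under (P), take $0<T<T_c$. Let $s\varphi$ be the solution of the gap equation constructed below.

**Lemma 3.** *Uniformly in each family:*

- *$S\varphi=\lambda\varphi$, and $1-S\ge c$ on $\varphi^\perp$;*
- *$s\le C$ and $\|t\|_2\ge c$;*
- *$t$ and $f$ are bounded in Schwartz space, and $|k^{(i)}(\xi)|\le C_i\langle\xi\rangle^{-1-i}$.*

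*In family (ii), $\lambda=1$ and $s^2\ge c(T_c-T)$.*

*Proof. Construction of (ii).* For real radial $\phi=\phi(x-y)$ and $g=2\widehat{v\phi}$,
$$\mathcal J(\phi,0)=F_T^{\rm n}+\|\phi\|_2^2-\int_pT\ln\frac{\cosh(E/2T)}{\cosh(\xi/2T)}.$$
The integrand lies between $0$ and $\min(|g|/2,g^2/4|\xi|)$, and $\|g\|_2+\|g\|_{C^1}\le C\|\phi\|_2$. So the functional is coercive uniformly in $T$, and the integral is weakly continuous. A minimizer exists, is bounded uniformly in $T$, and solves $\phi=S\phi$. It is nonzero because $T<T_c$.

Replace $\hat\alpha_\Delta$ by $|\hat\alpha_\Delta|$. This preserves $\gamma$ and the entropy, and by (P) it does not decrease $\|v\alpha\|_\tau$. By (2) we may therefore choose a minimizer with $g\ge0$. Write it as $s\varphi$.

The nonzero spectrum of $S$ is that of the kernel $k^{1/2}(p)\hat V(p-q)k^{1/2}(q)$. This kernel is nonnegative and is positive near the diagonal, so it is irreducible. It has the nonnegative eigenfunction $k^{1/2}g$ with eigenvalue $1$. By Perron–Frobenius, $1$ is the top eigenvalue and is simple.

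*Uniformity in (ii).* Let $T_i\to T_*\in[0,T_c]$. Pass to a subsequence with $g_i\to g\ge0$ locally uniformly.

Suppose $T_*=0$. The gap equation and Fatou's lemma give $g\ge(2\pi)^{-d}\hat V*(1_{g>0}\,g/E)$. So either $g>0$ everywhere or $g\equiv0$. In the second case $k_i\to1/|\xi|$, which is not locally integrable. Fatou's lemma then gives $\|S_i\|\to\infty$, contradicting $\|S_i\|=1$.

It follows that $E+T\ge c$ throughout the family. For every $T_*$, the functions $k_i$ then converge uniformly to a positive function, and $S_i$ converges in norm. Perron–Frobenius applied to the limit gives the uniform spectral gap. In family (i) the gap follows from (S).

*Regularity.* The series for $\kappa_T$ gives $|\kappa_T^{(i)}(y)|\le C_i(T^2+y)^{-1/2-i}$. Hence $k\le C\langle p\rangle^{-2}$. Iterating $\lambda v\varphi=Vk(h_0)v\varphi$ bounds $v\varphi$ in Schwartz space. A radial Schwartz function is a Schwartz function of $\xi$, so the bounds on $t,k,f$ follow. Also $\lambda=\int_pkt^2$ gives $\|t\|_2\ge c$.

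*Size of $s$.* Let $t_c$ be the function $t$ at $T_c$, and let $T'=\max(T,T_c/2)$. In family (ii),
$$1\ge\int_pt_c^2\,\kappa_T(E^2)\ge\int_pt_c^2\,\kappa_{T'}(E^2)\ge1+c(T_c-T)-Cs^2.\qquad∎$$

## 4. Local gauges

Fix a radial $\rho\ge0$ in $C_c^\infty(\{|x|<1\})$ with $\int\rho=1$. Let $\mathcal N$ be the Newton kernel minus its convolution with $\rho$. It has compact support, and $\nabla\mathcal N\in L^1\cap L^{4/3}$. Put
$$a^\sharp=\operatorname{curl}(\mathcal N*B),\qquad\tilde A=A-a^\sharp,\qquad\tilde B=\operatorname{curl}\tilde A=\rho*B .$$
Let $\theta(x,y)$ be the integral of $\tilde A$ along the segment from $y$ to $x$. In a divergence-free gauge $\tilde A$ is smooth. A gauge change adds $\vartheta(x)-\vartheta(y)$ to $\theta$, and all constructions below are covariant.

The unitary $(U_zu)(x)=e^{i\theta(x,z)}u(x-z)$ satisfies $U_z^*h_AU_z=h_{a_z}$, where
$$a_z(x)=a^\sharp(z+x)+\int_0^1\beta\,\tilde B(z+\beta x)\times x\,d\beta .$$
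This expression is linear in $B(z+\cdot)$. It equals $\frac12B\times x$ for constant $B$. Set
$$b(z)^2=\int\langle x\rangle^{-4}|B(z+x)|^2dx,\qquad\|a\|_*=\|\langle x\rangle^{-4}a\|_{L^4}.$$
We have $|\tilde B(z+x)|\le C\langle x\rangle^2b(z)$. Together with Young's inequality for $a^\sharp$, this gives
$$\|a_z\|_*\le Cb(z).\tag{5}$$
The quantity $\Theta_z(x,y)=\theta(z+x,z+y)+\theta(z+y,z)-\theta(z+x,z)$ is the flux of $\tilde B$ through a triangle. Hence
$$|\Theta_z(x,y)|\le Cb(z)\langle y\rangle^3\langle x-y\rangle^3.\tag{6}$$

Write $Y=O_w(\beta)$ if for every $N$ there is $N'$ with $\|\langle x\rangle^NY\langle x\rangle^{-N'}\|\le C_N\beta$. Write $O_{\rm HS}(\beta)$ for the same statement in Hilbert–Schmidt norm. Such bounds can be multiplied.

**Lemma 4.** *Let $|F^{(i)}(\xi)|\le C_i\langle\xi\rangle^{-1-i}$ for all $i$. Then $F(h_a)=O_w(1)$, uniformly in $a$. For $\|a\|_*\le1$,*
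$$F(h_a)=F(h_0)+F_1(a)+F_2(a)+O_w(\|a\|_*^3),$$
*where $F_1$ is linear, $F_2$ is quadratic, and $F_i(a)=O_w(\|a\|_*^i)$. If $F$ is Schwartz or $F=(\xi+\mu+1)^{-1}$, then $F(h_0)=O_{\rm HS}(1)$ and the expansion holds with $O_{\rm HS}$. All terms depend linearly and continuously on $F$.*

*Proof.* Let $G_a=(h_a-\zeta)^{-1}$ and $\varkappa=\langle\zeta\rangle/\operatorname{dist}(\zeta,[-\mu,\infty))$. Let $\mathcal H_a^+$ be the form domain, with squared norm $\|(\nabla-ia)u\|^2+\langle\zeta\rangle\|u\|^2$, and let $\mathcal H_a^-$ be its dual. Then $G_a:\mathcal H_a^-\to\mathcal H_a^+$ has norm at most $C\varkappa$.

The operator $[h_a,\langle x\rangle^N]\langle x\rangle^{1-N}:\mathcal H_a^+\to\mathcal H_a^-$ is bounded uniformly in $a$. By induction, first with bounded approximations of the weight,
$$\|\langle x\rangle^NG_a\langle x\rangle^{-N}\|_{\mathcal H_a^-\to\mathcal H_a^+}\le C_N\varkappa^{N+1}.$$

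The diamagnetic and Sobolev inequalities give $\|\langle x\rangle^{-4}au\|_2\le C\|a\|_*\|u\|_{\mathcal H^+_{a'}}$ for every $a'$. So for $\|a\|_*\le1$, the weight $\langle x\rangle^{-4}$ maps $\mathcal H_a^+$ and $\mathcal H_0^+$ boundedly into each other. Likewise, the linear and quadratic parts of
$$\mathcal V=h_a-h_0=i(\nabla\cdot a+a\cdot\nabla)+|a|^2$$
are $O_w(\|a\|_*)$ and $O_w(\|a\|_*^2)$ as maps $\mathcal H_0^+\to\mathcal H_0^-$. Now expand
$$G_a=G_0-G_0\mathcal VG_0+G_0(\mathcal VG_0)^2-G_a(\mathcal VG_0)^3$$
and collect terms by degree. The asserted bounds hold as maps $\mathcal H_0^-\to\mathcal H_0^+$, up to powers of $\varkappa$. As maps on $L^2$ they gain a factor $\langle\zeta\rangle^{-1}$.

Insert this in the Helffer–Sjöstrand formula, with an almost analytic extension satisfying $|\bar\partial\tilde F|\le C_M\langle\zeta\rangle^{-2}\varkappa^{-M}$. This proves the $O_w$ statements.

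The map $\langle x\rangle^{-1}:H^1\to L^2$ lies in the Schatten class of order $4$, by the Kato–Seiler–Simon inequality. One more weight on each side therefore makes every resolvent term Hilbert–Schmidt. For Schwartz $F$, the rapid decay of $\bar\partial\tilde F$ makes the integral converge. ∎

Let $I$ be the indicator of the unit cube. Define
$$\nu(a)=\operatorname{Tr}If(h_a)I,\qquad S(a)=vk(h_a)v .$$
Both are bounded uniformly in $a$; for $\nu$ use the diamagnetic inequality. By complex conjugation, $\nu(a)$ and $\langle\varphi,S(a)\varphi\rangle$ are even in $a$.

Factor $f$ as $(\xi+\mu+1)^{-1}$ times a Schwartz function. Lemma 4 then gives a uniformly bounded quadratic form $\nu_2$ such that, for all $a$,
$$|\nu(a)-\nu(0)-\nu_2(a)|\le C\|a\|_*^2\min(1,\|a\|_*).\tag{7}$$
It also gives
$$\|S(a)-S\|\le C\|a\|_*,\qquad|\langle\varphi,(S(a)-S)\varphi\rangle|\le C\|a\|_*^2.\tag{8}$$
For constant $B$, summing over Landau levels with the Euler–Maclaurin formula gives
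$$\nu_2(\tfrac12B\times x)=-\frac{|B|^2}6\int_pf''(\xi).\tag{9}$$
For $s=0$ and $T=T_c$ this equals $\chi|B|^2$.

## 5. Coercivity

For a pair field put $\Phi_y=U_y^*\phi(\cdot,y)\in L^2(\mathbb R^d)$. Decompose
$$\Phi_y=\psi_0(y)\varphi+\eta(y),\qquad\eta(y)\perp\varphi .$$
Let $X_n^z$ and $W^z$ be $X_n$ and $W$ conjugated by $U_z\oplus\bar U_z$, so that $h_{\pm A}$ becomes $h_{\pm a_z}$. Identity (3) reads
$$\mathcal J(\phi,A)=\nu(0)+\mathbb M\,\mathfrak e,\qquad\mathfrak e(z)=\nu(a_z)-\nu(0)+q(z)+\mathcal R(z),\tag{10}$$
where
$$q(z)=\langle\Phi_z,(1-S(a_z))\Phi_z\rangle,\qquad\mathcal R(z)=\frac T2\sum_n\operatorname{Tr}I\ell(X_n^z)I\ge0 .$$
By (5) and (8),
$$q=(1-\lambda)|\psi_0|^2+\langle\eta,(1-S)\eta\rangle+O\big(b^2\|\Phi\|^2+b\|\Phi\|\|\eta\|\big).\tag{11}$$

For the rest of this section $\phi$ is regular, so $\|\Phi_y\|\le C_*$. For quantities of charge two, such as $\psi_0$ and $\eta$, write $F^z(y)=e^{-2i\theta(z+y,z)}F(z+y)$. The kernel $\phi_z=U_z^*\phi\bar U_z$ is symmetric, and
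$$\phi_z(x,y)=e^{i\Theta_z(x,y)}\big[\psi_0^z(y)\varphi(x-y)+\eta^z(y)(x-y)\big].\tag{12}$$
Define the order parameter and a local error size by
$$\psi(z)=\int\rho(y)\psi_0^z(y)\,dy,\qquad m(z)^2=b(z)^2+\int\langle y\rangle^{-4}\|\eta(z+y)\|^2dy .$$
Put $\tilde\nabla=\nabla-2i\tilde A$ and $\phi_z'(x,y)=\phi_z(x,y)-\psi(z)\varphi(x-y)$. Let $\mathcal K$ be the space $L^2(\langle y\rangle^{-22}\langle x-y\rangle^{-6}dx\,dy)$.

**Lemma 5.** *We have $|\psi|\le C$ and*
$$|\tilde\nabla\psi(z)|^2+\int_{|y|\le1}|(\psi_0-\psi)(z+y)|^2dy+\|\phi_z'\|_{\mathcal K}^2\le Cm(z)^2.\tag{13}$$
*Moreover, in $\mathcal K$,*
$$\phi_z'(x,y)=(\psi_0^z(y)-\psi(z))\varphi(x-y)+\eta^z(y)(x-y)+O\big(b(|\psi|+m)\big).\tag{14}$$

*Proof.* The symmetry of (12) gives
$$|\varphi(r)||\psi_0^z(y+r)-\psi_0^z(y)|\le|\eta(z+y)(r)|+|\eta(z+y+r)(-r)|+C|\varphi(r)||\Theta_z(y+r,y)| .$$
Put $\varrho(r)^2=\int\langle y\rangle^{-10}|\psi_0^z(y+r)-\psi_0^z(y)|^2dy$. By Lemma 3, $|\varphi|\ge c$ on a ball of radius $2c_1$ centered at a point $r_0$, with $c_1^{-1},|r_0|\le C$. By (6), the integral of $\varrho^2$ over this ball is at most $Cm^2$.

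For $|r|\le c_1$ we have $\varrho(r)\le\varrho(r+r')+C\varrho(r')$. Averaging over $|r'-r_0|\le c_1$ gives $\varrho(r)\le Cm$. Telescoping gives $\varrho(r)\le C\langle r\rangle^6m$ for all $r$. Consequently
$$\int\langle y\rangle^{-16}|\psi_0^z(y)-\psi(z)|^2dy\le C\int\langle r\rangle^{-16}\varrho(r)^2dr\le Cm^2.\tag{15}$$

The error in (14) is $(1-e^{-i\Theta_z})\phi_z$. By (6), regularity and (15), its $\mathcal K$-norm is at most $Cb\min(1,|\psi|+m)$. This proves (14) and the bound on $\phi_z'$.

Next differentiate $\psi(z)=\int\rho(y-z)e^{2i\theta(z,y)}\psi_0(y)dy$. For $|y-z|\le1$ we have $|\nabla_z\theta(z,y)-\tilde A(z)|\le Cb(z)$. Hence
$$\tilde\nabla\psi(z)=-\int\nabla\rho(y)\,(\psi_0^z(y)-\psi(z))\,dy+O(b)=O(m).$$
The remaining bound in (13) follows from (15) and
$$\psi^z(y)-\psi(z)=\int_0^1y\cdot(\tilde\nabla\psi)^z(\beta y)\,d\beta.\tag{16}$$
∎

Put $Y_z=v\phi_z'$. In operator formulas, $t$ and $R_n$ without an argument mean $t(h_0)$ and $R_n(h_0)$. The gap operator in the local gauge is then $\Delta_z=-2(\psi(z)t+Y_z)$.

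**Lemma 6.** *Fix compactly supported $u,u'\in L^2$, and let $\omega_n$ range over a compact subset of $(0,\infty)$. Up to errors $O(m^2+b(|\psi|+s))$,*
$$\langle u,(X_n^z)_{11}u'\rangle=4\big\langle R_nu,\big[(|\psi|^2-s^2)t^2+\psi\,tY_z^*+\bar\psi\,Y_zt\big]R_nu'\big\rangle,$$
$$\langle u,(X_n^z)_{12}u'\rangle=-2\big\langle R_nu,[h_0,Y_z]R_nu'\big\rangle .$$

*Proof.* Apply Lemma 4 to $R_n$, $\xi R_n-1$ and $tR_n$. Replacing $a_z$ by $0$ in these operators costs $O_w(b)$.

By (13) and the decay of $v$, $\|Y_z\langle x\rangle^{-11}\|\le Cm$. The same holds for $Y_z^*=\bar Y_z$. Also $\|\Delta_z\|\le C$, by regularity and Schur's test. So the replacement changes the matrix elements by $O(b(|\psi|+m+s))$.

Now insert $\Delta_z=-2(\psi t+Y_z)$. The term $Y_zY_z^*$ contributes $O(m^2)$, and $t$ commutes with $h_0$. ∎

Call a probability density $\varpi$ *slow* if it is an average of translates of $c\,\varepsilon^d\langle\varepsilon z\rangle^{-4}$, for some $0<\varepsilon\le1$. With a constant depending only on $d$,
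$$\varpi*\langle\cdot\rangle^{-4}\le C\varpi,\qquad\varpi(z)\le C\varpi(z')\quad\text{for }|z-z'|\le1.\tag{17}$$
For the first bound, split the convolution integral at $|y|=|z|/2$. Write $\mathbb EF=\int\varpi F$. The mean $\mathbb M$ is the special case in which the translates are averaged over a cell.

**Proposition 7.** *For every regular pair field, every reference and every slow density,*
$$\mathbb E\big[\mathfrak e+C_1|B|^2+(\lambda-1)|\psi_0|^2\big]\ \ge\ c\,\mathbb E\big[m^2+(|\psi|^2-s^2)^2+\mathcal R\big].$$

*Proof.* By (7), (11), the spectral gap and $\|\Phi\|\le C_*$,
$$\mathfrak e+(\lambda-1)|\psi_0|^2\ge c\|\eta\|^2+\mathcal R-Cb^2.\tag{18}$$
By (17), $\mathbb Eb^2\le C\mathbb E|B|^2$ and $\mathbb Em^2\le C\mathbb E[|B|^2+\|\eta\|^2]$. It therefore suffices to show that
$$(|\psi|^2-s^2)^2\le C(\mathcal R+m^2).$$
This is trivial where $m\ge1$. Suppose $m\le1$.

There are at least $c/T$ frequencies $\omega_n\in[1,1+8\pi T_c]$. For these, $\|X_n\|\le C$, so $\ell(X_n)\ge cX_n^2$. Let $u$ be the indicator function of the unit cube. Then $\operatorname{Tr}I\ell(X_n^z)I\ge c\langle u,(X_n^z)_{11}u\rangle^2$. By Lemma 6,
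$$\langle u,(X_n^z)_{11}u\rangle=4(|\psi|^2-s^2)\|tR_nu\|^2+O(m).$$
Finally, $\|tR_nu\|\ge c$. This holds because $\hat u\ne0$ almost everywhere and $t$ ranges over a compact set of nonzero Schwartz functions. ∎

## 6. Proof of Theorem A

Let $T>0$, and use family (ii). Given a state, take $\phi$ from Lemma 1 and put $\mathcal D=\mathbb M[m^2+(|\psi|^2-s^2)^2]$. Proposition 7 gives
$$\mathcal F_T(\Gamma,A)+C_1\mathbb M|B|^2\ge\nu(0)+c\mathcal D+\|v\alpha-\phi\|_\tau^2.\tag{19}$$
For $\phi=s\varphi(x-y)$ and $A=0$ we have $\mathfrak e=0$. By (2) and (19), $F_T=\nu(0)$, and the homogeneous state attains this value.

Replace $\psi$ by $\psi\min(1,s/|\psi|)$. This increases neither $|\tilde\nabla\psi|$ nor $\big||\psi|^2-s^2\big|$. The current $J=\operatorname{Im}(\bar\psi\tilde\nabla\psi)$ is periodic and satisfies
$$\operatorname{curl}J=\operatorname{Im}\big(\overline{\tilde\nabla\psi}\times\tilde\nabla\psi\big)-2|\psi|^2\tilde B.\tag{20}$$
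Equivalently,
$$2s^2\tilde B=2(s^2-|\psi|^2)\tilde B+\operatorname{Im}\big(\overline{\tilde\nabla\psi}\times\tilde\nabla\psi\big)-\operatorname{curl}J .$$
Pair this with $H$, and use $|\tilde B|+|\tilde\nabla\psi|\le Cm$ and $|J|\le Csm$. Also $\mathbb M[(B-\tilde B)\cdot H]=\mathbb M[a^\sharp\cdot\operatorname{curl}H]$, with $\mathbb M|a^\sharp|^2\le C\mathcal D$. We obtain
$$|\mathbb M[B\cdot H]|\le Cs^{-2}\|H\|_\infty\mathcal D+Cs^{-1}\mathcal D^{1/2}\big(\mathbb M|\operatorname{curl}H|^2\big)^{1/2}.$$
Since $s^2\ge c(T_c-T)$, for small $c_0$ this gives
$$2\sigma|\mathbb M[B\cdot H]|\le\frac c2\mathcal D+\frac{C_0\sigma^2}{T_c-T}\mathbb M|\operatorname{curl}H|^2 .$$
Together with (19), this proves the inequality for $\sigma\ge2C_1$, with the additional term $\frac c2\mathcal D+\|v\alpha-\phi\|_\tau^2$ on the right.

For constant $H$, a minimizer therefore has $B=0$, $\mathcal D=0$, $v\alpha=\phi$ and $\Gamma=\Gamma_{-2v\phi}$. In the gauge $A=0$, Lemma 5 shows that $\phi=\psi\varphi(x-y)$ with $\psi$ a constant of modulus $s$. This proves uniqueness.

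For $T=0$, use $\mathcal F_0\ge\mathcal F_T$ and let $T\downarrow0$. Since $F_T$ is concave in $T$, we have $\liminf_{T\downarrow0}F_T\ge F_0$. ∎

## 7. The sharp lower bound

We treat the two limits together, with $\delta=\varepsilon^{1+j}$:

| Regime | $j$ | Reference | $\nu(0)$ | $\sigma$ |
|---|---|---|---|---|
| London | $0$ | (ii), fixed $T$ | $F_T$ | $\varepsilon^{-2}$ |
| GL | $1$ | (i), $T=T_c(1-D\varepsilon^2)$ | $F_T^{\rm n}$ | fixed, $\ge\sigma_0$ |

In limiting formulas, the GL reference is taken at $T_c$. Extend the definition of $\Lambda_0$ to both regimes by
$$\Lambda_0=\tfrac14\langle x_1\varphi,(1-S)x_1\varphi\rangle+2\int_p|\kappa_T'(E^2)|\,t^2\big(p_1^2+s^2(\partial_{p_1}t)^2\big)>0.\tag{21}$$
Write $\Pi=(\nabla-2i\mathsf A)\Psi$. In the GL regime let $\mathfrak e_\infty=\mathfrak e_{\rm GL}$. In the London regime let $\mathfrak e_\infty=\Lambda_0|\Pi|^2+|\mathsf B-\mathsf H|^2$, with the constraint $|\Psi|=s$.

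Regard functions of $z$ as functions of $Z=\varepsilon z$. Fix a cell or cube $Q$. Let $\mathbb E$ be integration in $Z$ against the probability density proportional to $1_Q*\langle\cdot\rangle^{-4}$. In the variable $z$ this density is slow.

**Proposition 8.** *Let $(\phi_\varepsilon,A_\varepsilon)$ be regular, with arbitrary periods, and suppose that*
$$\mathcal I_\varepsilon=\delta^{-2}\,\mathbb E[\mathfrak e+\sigma|B-H|^2]$$
*is bounded above. Along a subsequence and after gauge transformations, $\mathsf A_\varepsilon\rightharpoonup\mathsf A$ in $H^1_{\rm loc}$ and $\varepsilon^{-j}\Phi_z\to\Psi(Z)\varphi$ in $L^2(\mathbb E;L^2)$. Here $\Psi\in H^1_{\rm loc}$, with $|\Psi|=s$ if $j=0$. Moreover*
$$\mathcal I_\varepsilon\ge\mathbb E\,\mathfrak e_\infty(\Psi,\mathsf A)+c\,\mathbb E|\mathsf B_\varepsilon-\mathsf B|^2-o(1).$$

*Proof.* **Step 1: compactness.** In the GL regime, (4) and (13) give
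$$|\lambda-1|\,\mathbb E|\psi_0|^2\le C\varepsilon^2\mathbb E[|\psi|^2+m^2].$$
The right side of Proposition 7 absorbs this at a cost $O(\varepsilon^4)$. Use $|B-H|^2\ge\frac12|B|^2-|H|^2$ and take $\sigma_0>2C_1$. In both regimes we get
$$\mathbb E[m^2+(|\psi|^2-s^2)^2+\mathcal R]\le C\delta^2,\qquad\mathbb E|B|^2\le C\varepsilon^4.\tag{22}$$

The regularized Poincaré operator $\mathcal P$ of [CM] satisfies $\operatorname{curl}\mathcal P\mathsf B=\mathsf B$ when $\operatorname{div}\mathsf B=0$. It is bounded from $L^2$ to $H^1$ on every ball or cube containing a fixed small ball. Choose the gauge $\mathsf A_\varepsilon=\mathcal P\mathsf B_\varepsilon$. Along a subsequence, $\mathsf A_\varepsilon\rightharpoonup\mathsf A$ in $H^1_{\rm loc}$ and $\mathsf B_\varepsilon\rightharpoonup\mathsf B$ in $L^2(\mathbb E)$. Since $\mathbb E|a^\sharp|^2\le C\varepsilon^4$, also $\varepsilon^{-1}\tilde A\to\mathsf A$ in $L^2_{\rm loc}$.

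By (13) and (22), $\varepsilon^{-j}\psi$ is bounded in $L^4(\mathbb E)$ and $\delta^{-1}\tilde\nabla\psi$ is bounded in $L^2(\mathbb E)$. So $\varepsilon^{-j}\psi$ is bounded in $W^{1,4/3}_{\rm loc}(dZ)$. By Rellich's theorem and the $L^4$ bound, we may assume
$$\varepsilon^{-j}\psi\to\Psi,\qquad\delta^{-1}\tilde\nabla\psi\rightharpoonup\Pi\qquad\text{in }L^2(\mathbb E).$$
Since $\mathsf A,\Psi\in L^4_{\rm loc}$, we have $\Psi\in H^1_{\rm loc}$. The convergence of $\Phi_z$ and the London constraint follow from (13) and (22).

We may also assume that $\delta^{-1}\eta\rightharpoonup\eta_\infty$ in $L^2(\mathbb E;L^2)$, and that $\delta^{-1}(\psi_0-\psi)$ and $\delta^{-1}(|\psi|^2-s^2)$ converge weakly.

**Step 2: the first correction to the pair field.** For fixed $y$, $\theta(z+y,z)\to0$ in $L^2_{\rm loc}(dZ)$, and the shift $\varepsilon y$ tends to zero. So if $F_\varepsilon\rightharpoonup F$ in $L^2_{\rm loc}(dZ)$, then also $F_\varepsilon^z(y)\rightharpoonup F$.

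Apply this to $\delta^{-1}(\psi_0-\psi)$ and to (16). It follows that $\delta^{-1}(\psi_0^z(y)-\psi(z))$ converges weakly to $y\cdot\Pi$ plus a function of $Z$ alone. Integration against $\rho(y)$ shows that this function vanishes.

By (22), the errors in (14) and in Lemma 6 are $o(\delta)$ in $L^1(\mathbb E)$. Therefore
$$\delta^{-1}\phi_z'(x,y)\rightharpoonup(y\cdot\Pi)\varphi(x-y)+\eta_\infty(x-y)\quad\text{in }L^2(\mathbb E;\mathcal K).$$
The limit is symmetric in $x$ and $y$. This forces
$$\eta_\infty(r)=\tfrac12(r\cdot\Pi)\varphi(r)+\eta_{\rm ev}(r),\qquad\eta_{\rm ev}\text{ even}.\tag{23}$$
Hence
$$\delta^{-1}Y_z\rightharpoonup\tfrac12\big((\Pi\cdot x)t+t(\Pi\cdot x)\big)+\widehat{v\eta_{\rm ev}}(-i\nabla).$$

Insert this in Lemma 6, using $[h_0,x]=-2ip$ and $[x,t]=i\nabla_pt$. The matrix elements of $\delta^{-1}X_n^z$ converge, as distributions in $Z$, to those of a Fourier multiplier $R_n^2\mathsf W$. It is Hermitian, with $\mathsf W_{22}(p)=\mathsf W_{11}(-p)$ and
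$$\mathsf W_{12}=4i\,t\,\Pi\cdot p,\qquad\mathsf W_{11}=\begin{cases}4|\Psi|^2t^2&\text{(GL)},\\ -4t\,\mathsf J\cdot\nabla_pt+\mathsf W_{\rm ev}&\text{(London)}.\end{cases}\tag{24}$$
Here $\mathsf W_{\rm ev}$ is real and even in $p$. In the London regime we have written $\bar\Psi\Pi=i\mathsf J$, so that $\mathsf J$ is real and $|\mathsf J|=s|\Pi|$.

**Step 3: the term $\mathcal R$.** Put $\tilde\ell(x)=\operatorname{sgn}(x)\sqrt{2\ell(x)}$. Then $|\tilde\ell(x)-x|\le C\ell(x)$ on $(-1,\infty)$, and
$$\mathcal R=\frac T4\sum_n\|\tilde\ell(X_n^z)I\|_{\rm HS}^2 .$$
For compactly supported $u$, the quantity $\langle u,\ell(X_n^z)u\rangle$ is bounded by a constant times a finite sum of translates of $\mathcal R$. By Cauchy–Schwarz and (22), the matrix elements of $\tilde\ell(X_n^z)-X_n^z$ are $O(\delta^2)$ in $L^1(\mathbb E)$.

Thus the bounded sequence $\delta^{-1}\tilde\ell(X_n^z)I$ converges weakly to $R_n^2\mathsf WI$ in $L^2(\mathbb E;{\rm HS})$. Use lower semicontinuity for each $n$, Fatou's lemma, and $4T\sum_nR_n^4=|\kappa_T'(E^2)|$. This gives
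$$\liminf\delta^{-2}\mathbb E\mathcal R\ge\frac18\,\mathbb E\int_p|\kappa_T'(E^2)|\big(\mathsf W_{11}^2+|\mathsf W_{12}|^2\big).\tag{25}$$
By parity, dropping $\mathsf W_{\rm ev}$ can only lower the right side. What remains is $\mathbb E|\Pi|^2$ times the second term of (21), plus $\Lambda_2\mathbb E|\Psi|^4$ in the GL regime.

**Step 4: the term $q$.** In the limit, $1-S$ is nonnegative and commutes with parity. By (23),
$$\mathbb E\langle\eta_\infty,(1-S)\eta_\infty\rangle\ge\tfrac14\langle x_1\varphi,(1-S)x_1\varphi\rangle\,\mathbb E|\Pi|^2.\tag{26}$$
Weak convergence also gives
$$\mathbb E|\mathsf B_\varepsilon-\mathsf H|^2=\mathbb E|\mathsf B-\mathsf H|^2+\mathbb E|\mathsf B_\varepsilon-\mathsf B|^2+o(1).\tag{27}$$
In the London regime, $\nu(a_z)-\nu(0)$ and the error in (11) have mean $O(\varepsilon^3)=o(\delta^2)$. Lower semicontinuity and (25)–(27) complete the proof in that case.

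**Step 5: the magnetic terms in the GL regime.** Let $\mathcal O=\{b+\|\Phi\|\le\varepsilon^{1/2}\}$. By (22), $\mathbb E1_{\mathcal O^c}\le C\varepsilon$. Use (7) and (11) on $\mathcal O$, and (18) on its complement:
$$\mathfrak e\ge\nu_2(a_z)+(1-\lambda)|\psi_0|^2+1_{\mathcal O}\langle\eta,(1-S)\eta\rangle+\mathcal R-C\varepsilon^{1/2}(b^2+\|\eta\|^2)-C1_{\mathcal O^c}b^2 .$$
Divide by $\varepsilon^4$ and take $\mathbb E$. By (4), the second term tends to $-D\Lambda_1\mathbb E|\Psi|^2$. Since $\delta^{-1}1_{\mathcal O}\eta\rightharpoonup\eta_\infty$, the third term is handled by (26). The fourth is handled by (25), and the fifth tends to zero.

For the first and last terms, write
$$\varepsilon^{-2}B(z+x)=\mathsf B_\varepsilon(Z+\varepsilon x)=\mathsf B(Z)+\mathsf B_\varepsilon'(Z,x).$$
In the space $L^2(\mathbb E\otimes\langle x\rangle^{-4}dx)$ we have $\mathsf B(Z+\varepsilon x)\to\mathsf B(Z)$, by (17) and density. Hence, in that space,
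$$\mathsf B'_\varepsilon\rightharpoonup0,\qquad\|\mathsf B'_\varepsilon\|^2\le C\,\mathbb E|\mathsf B_\varepsilon-\mathsf B|^2+o(1).$$
By (5), $\nu_2(a_z)$ is a bounded quadratic form in $B(z+\cdot)$, and it depends continuously on $T$. So its cross term vanishes in the limit. Using (9) and $\mathbb E[1_{\mathcal O^c}|\mathsf B|^2]\to0$, we obtain
$$\varepsilon^{-4}\mathbb E\big[\nu_2(a_z)-C1_{\mathcal O^c}b^2\big]\ge\chi\,\mathbb E|\mathsf B|^2-C_2\,\mathbb E|\mathsf B_\varepsilon-\mathsf B|^2-o(1).$$
The constant $C_2$ depends only on $V,\mu,d$. By (27), the field energy absorbs the negative term when $\sigma_0>C_2$. ∎

## 8. The upper bound

**Proposition 9.** *Let $(\Psi,\mathsf A)$ be smooth and $\mathcal L$-periodic up to gauge, with $|\Psi|=s$ if $j=0$. There are states with $A(x)=\varepsilon\mathsf A(\varepsilon x)$ and*
$$\mathcal G_{T,H}\le\nu(0)+\delta^2\,\mathbb M\,\mathfrak e_\infty(\Psi,\mathsf A)+o(\delta^2).$$

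*Proof.* Put $\psi_1(x)=\varepsilon^j\Psi(\varepsilon x)$ and
$$\phi(x,y)=\tfrac12\varphi(x-y)\big[e^{i\theta(x,y)}\psi_1(y)+e^{i\theta(y,x)}\psi_1(x)\big].$$
By (2) and (10), it suffices to compute $\mathbb M\,\mathfrak e$. All estimates below are uniform in $z$.

The functions $a_z$ and $\Theta_z$ and their derivatives are $O(\varepsilon^2)$, with polynomial growth. Taylor expansion of $\psi_1^z$ gives
$$\phi_z(x,y)=\varphi(x-y)\Big[\varepsilon^j\Psi(Z)+\delta\,\frac{x+y}2\cdot\Pi(Z)+O(\varepsilon\delta)\Big].$$
The remainder and its first two derivatives are $O(\varepsilon\delta)$ with polynomial growth in $x,y$.

Setting $y=0$ and using (11), we get
$$\delta^{-2}q\to\tfrac14\langle x_1\varphi,(1-S)x_1\varphi\rangle|\Pi|^2-jD\Lambda_1|\Psi|^2 .$$
By (7) and (9), $\delta^{-2}(\nu(a_z)-\nu(0))\to j\chi|\mathsf B|^2$.

The function $v\varphi$ is Schwartz, and Lemma 4 gives $g(h_{a_z})^2=g(h_0)^2+O_{\rm HS}(s^2\varepsilon^2)$. Inserting the expansion of $\phi_z$ into the definition of $W$ therefore gives
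$$\delta^{-1}W^z=\mathsf W(Z)+O_{\rm HS}(o(1)),$$
where $\mathsf W$ is given by (24) with $\mathsf W_{\rm ev}=0$. By Lemma 4, $\delta^{-1}X_n^zI\to R_n^2\mathsf WI$ in Hilbert–Schmidt norm for each $n$.

The same estimate shows that the block of $W$ between unit cubes at distance $r$ has Hilbert–Schmidt norm $O(\delta\langle r\rangle^{-4})$. By Schur's test, $\|W\|+\|W\|_\tau\le C\delta$. Hence
$$\|X_n\|+\|X_n\|_\tau\le C\delta\,\omega_n^{-2}.$$
So $\ell(X_n)\le(\frac12+C\delta)X_n^2$, and dominated convergence applies to the sum over $n$. Thus $\limsup\delta^{-2}\mathbb M\mathcal R$ is at most the right side of (25). Adding the field energy completes the proof. ∎

## 9. Proofs of Theorems B and C and of Corollary D

### Fixed lattice

Take $Q$ to be a cell of $\mathcal L$. Then $\mathbb E=\mathbb M$ on periodic functions. Lemma 1 and Proposition 8 give a lower bound for any sequence of states with $\mathcal G_{T,H}\le\nu(0)+C\delta^2$.

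The limit $(\Psi,\mathsf A)$ is periodic up to gauge. Indeed, the gauge functions associated with a lattice vector are bounded in $H^2_{\rm loc}(dZ)$ modulo $2\pi$, so a subsequence converges locally uniformly.

*Proof of Theorem C(a).* Any GL configuration has a gauge in which $\mathsf A$ is linear plus periodic. In that gauge $\Psi$ is zero or an $H^1$ section of a smooth line bundle over the torus. So smooth configurations with the same flux are dense.

Propositions 8 and 9 now give the limit of the energy. For almost minimizers they also show that the limit is a minimizer and that $\mathbb M|\mathsf B_\varepsilon-\mathsf B|^2\to0$. By Lemma 1, $\|v\alpha-\phi\|_\tau=o(\varepsilon^2)$. Since $\phi(z+r,z)=e^{i\theta(z+r,z)}\Phi_z(r)$ and the phase tends to $1$ locally in measure, $v\alpha$ converges as stated. Both bounds preserve the flux. ∎

*Proof of Theorem B.* When $|\Psi|=s$ we have $\bar\Pi\times\Pi=0$. By (20), the periodic field $\mathsf A'=-\mathsf J/(2s^2)$ has curl $\mathsf B$. Also $\Lambda_0|\Pi|^2=4s^2\Lambda_0|\mathsf A'|^2$. This gives the lower bound, with $4s^2\Lambda_0$ in place of $n_s$.

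Proposition 9, with $\Psi=s$ and smooth periodic $\mathsf A$, gives the matching upper bound. The limiting functional is strictly convex, so $\mathsf B_\varepsilon$ converges to the curl of its minimizer. The London equation is the curl of its Euler–Lagrange equation.

It remains to show that $4s^2\Lambda_0=n_s$. Write $\partial=\partial_{p_1}$ and $\kappa'=\kappa_T'(E^2)<0$. Since $S\varphi=\varphi$,
$$\langle x_1\varphi,(1-S)x_1\varphi\rangle=\tfrac12\langle\varphi,[x_1,[x_1,S]]\varphi\rangle=\int_pt\,\partial t\,\partial k .$$
Using $\partial k=\kappa'(4\xi p_1+2g\,\partial g)$ and $g=2st$, formula (21) becomes
$$4s^2\Lambda_0=\int_p\kappa'\,\big(\xi p_1g\,\partial g-2g^2p_1^2\big).$$
The definition of $n_s$ reduces to the same integral, because
$$\int_p(1-\xi k)=\int_pp_1\partial(\xi k),\qquad\frac1{2T}\operatorname{sech}^2\frac E{2T}=k+2E^2\kappa'.\qquad∎$$

### Arbitrary periods

Let $\mathsf H$ be constant. Let $E^{\rm free}(R)$ be the infimum of the average of $\mathfrak e_{\rm GL}$ over a cube of side $R$, with no boundary conditions.

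**Lemma 10.** $\sup_RE^{\rm free}(R)\ge\inf_{\mathcal L}E_{\rm GL}(\mathcal L)$.

*Proof.* Add a constant to $\mathfrak e_{\rm GL}$ so that its potential term is nonnegative. Let $M$ be a large integer and $R=M^{M^2+1}$. Choose a configuration within $1/M$ of $E^{\rm free}(R)\le C$. By truncation we may assume $|\Psi|\le C$.

Let $\mathsf B_i$ be the function obtained by averaging $\mathsf B$ over the grid of subcubes of side $M^i$. The differences $\mathsf B_i-\mathsf B_{i+1}$ are orthogonal. So for some $1\le i\le M^2$ the mean of $|\mathsf B_i-\mathsf B_{i+1}|^2$ is at most $C/M^2$.

Hence there is a subcube $Q'$ of side $l=M^{i+1}$ on which the mean of $\mathfrak e_{\rm GL}+M|\mathsf B_i-\mathsf B_{i+1}|^2$ is at most $E^{\rm free}(R)+C/M$. Center $Q'$ at the origin, and let $\mathsf b$ be the mean of $\mathsf B$ on it. Then $|\mathsf b|\le C$.

Rescaled to the unit cube, $\mathsf B-\mathsf b$ tends weakly to zero in $L^2$ as $M\to\infty$. Since $\mathcal P$ is compact on $L^2$, there is a gauge in which $\mathsf A=\frac12\mathsf b\times Z+\mathsf a$ and the mean of $|\mathsf a|^2$ on $Q'$ is $o(l^2)$.

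Fix a small $\beta>0$. Multiply $\mathsf a$ by a cutoff $\zeta$ that vanishes near $\partial Q'$ and equals $1$ outside a boundary layer of width $\beta l$. Multiply $\Psi$ by a similar cutoff supported in $\{\zeta=1\}$. The new field is
$$\zeta\mathsf B+(1-\zeta)\mathsf b+\nabla\zeta\times\mathsf a .$$
By convexity, the mean energy increases by at most $C\beta+o(1)$.

Change $\mathsf b$ by $O(l^{-2})$ so that the flux through each face lies in $2\pi\mathbb Z$. This costs $o(1)$. Magnetic translations now extend the configuration periodically. Let $M\to\infty$ and then $\beta\to0$. ∎

*Proof of Theorem C(b).* The upper bound follows from part (a).

For the lower bound, take almost minimizing states with arbitrary periods, and their regular pair fields. Let $Q$ be a cube of side $R$. The mean $\mathbb M[\mathfrak e+\sigma|B-H|^2]$ is the average of $\mathbb E[\mathfrak e+\sigma|B-H|^2]$ over all translates of the state. After a suitable translation we therefore have
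$$\mathcal I_\varepsilon\le\varepsilon^{-4}(\mathcal G_{T,H}-F_T^{\rm n}).$$
By Proposition 8, the lower limit of the right side is at least $\mathbb E\,\mathfrak e_{\rm GL}(\Psi,\mathsf A)$ for some $(\Psi,\mathsf A)$. Since $\mathbb E$ is a mixture of averages over translates of $Q$, this is at least $E^{\rm free}(R)$. Lemma 10 completes the proof. ∎

*Proof of Corollary D.* Put $\mathsf H'=\sigma\mathsf H/(\sigma+\chi)$ and $E_{\rm n}=\sigma\chi|\mathsf H|^2/(\sigma+\chi)$. Then
$$\chi|\mathsf B|^2+\sigma|\mathsf B-\mathsf H|^2=E_{\rm n}+(\sigma+\chi)|\mathsf B-\mathsf H'|^2 .$$
Take $\mathsf B=\mathsf H'$, and let $\Psi$ be a small multiple of a periodic lowest Landau level function. Its eigenvalue is $2|\mathsf H'|<D\Lambda_1/\Lambda_0$. So $\inf_{\mathcal L}E_{\rm GL}<E_{\rm n}$.

For states with $\alpha=0$, the preceding lower bound produces $\Psi=0$. Their rescaled energy is therefore at least $E_{\rm n}-o(1)$.

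For states with $\mathbb MB=0$, we have $\mathcal G_{T,H}=\mathcal G_{T,0}+\sigma|H|^2$. By Theorem C(b) at zero field, their rescaled energy is at least
$$E_{\rm n}+(\sigma+\chi)|\mathsf H'|^2-\frac{D^2\Lambda_1^2}{4\Lambda_2}-o(1)\ge E_{\rm n}-o(1).$$
Both classes thus lie above the infimum by a fixed multiple of $\varepsilon^4$. ∎
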